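\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dd}{\mathrm d}
\newcommand{\DD}{\mathrm D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\fc}{\mathfrak c}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
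\newcommand{\zz}{\mathsf z}

\title{On the almost splitting of Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show that there is no dimensional spectral gap for the splitting of Ricci shrinkers: every sufficiently large dimension contains shrinkers with uniformly bounded curvature and no Euclidean factor whose first eigenvalues converge to $1/2$.
\end{abstract}
\tableofcontents

\section{Introduction}

A Ricci shrinker is a complete manifold $(M^n,g)$ with a function $f$ satisfying $\Ric+\nabla^2f=g/2$. Shrinkers model finite-time singularities of the Ricci flow, and their Euclidean factors enter the stratification of the singular set; see Perelman~\cite{Perelman} and Bamler~\cite{Bamler}. These factors can be read from the nonzero eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of $-\Delta_f$. One always has $\lambda_1\ge1/2$, and $\lambda_d=1/2$ exactly when $M$ splits off $\R^d$; see Hein--Naber~\cite{HN} and Cheng--Zhou~\cite{ChengZhou}.

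The gap problem asks whether the equality can be relaxed. Is there $\epsilon(n)>0$ such that every $n$-dimensional shrinker with $\lambda_1<1/2+\epsilon(n)$ splits off a line? The inequality $\Ric+\nabla^2f\ge g/2$ gives no such gap, so a positive answer would have to use the soliton equation.

A gap is known in several cases. The Lichnerowicz estimate gives $\lambda_1\ge n/(2n-2)$ for compact Einstein shrinkers, and compact K\"ahler shrinkers satisfy $\lambda_1\ge1$~\cite{Futaki}. For Gaussian splittings of complete K\"ahler shrinkers, see Xu--Zhang~\cite{XuZhang}. Li--Zhang--Zhang~\cite{LZZ} proved a gap theorem for $\lambda_n$, and for $\lambda_{n-1}$ and $\lambda_{n-2}$ under a noncollapsing assumption. For the lower eigenvalues they obtained an almost rigidity statement.

Further evidence comes from cylinders. Li--Wang~\cite{LiWang} showed that $\R\times\mathbb S^{n-1}$ is isolated among shrinkers. Colding--Minicozzi~\cite{CM} treated all round cylinders, using the fact that almost splitting propagates outward, and Li--Zhang~\cite{LiZhang} treated a class of stable Einstein factors. Recently Fang--Li~\cite{FL} proved that the cylinder over any rigid compact Einstein shrinker is rigid, and Li~\cite{Li} used their method to prove uniqueness of tangent flows for every compact Einstein factor.

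In this paper, we answer the gap problem in the negative. The answer remains negative if the curvature is bounded and the almost splitting holds pointwise on the whole manifold.

\begin{theorem}[No splitting gap]\label{thm:main}
For every sufficiently large $n$ there are a constant $C$ and a sequence of simply connected $n$-dimensional Ricci shrinkers $(M_i,g_i,f_i)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\Rm_{g_i}|\le C$, and $(M_i,g_i)$ has no Euclidean factor.
\item $\lambda_1(M_i)>1/2$ and $\lambda_1(M_i)\to1/2$.
\item As a manifold, $M_i=\R\times N_i$, and the coordinate $y$ on $\R$ satisfies
\[
 \sup_{M_i}\bigl(\bigl||\nabla y|_{g_i}-1\bigr|+|\nabla^2y|_{g_i}\bigr)\to0.
\]
\item Each $N_i$ carries a compact shrinker metric $g_{N_i}$ of diameter at most $C$, and the $C^2$ norm of $g_i-(\dd y^2+g_{N_i})$ on $\{|y|\le L\}$ tends to zero for every $L$.
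\end{enumerate}
\end{theorem}

The products $M_i\times\R^{d-1}$ show that a gap for $\lambda_d$ can hold only when $n-d$ is below an absolute constant. The product of $d\ge2$ copies of $M_i$ is connected at infinity, has no Euclidean factor, and satisfies $\lambda_d\to1/2$. Our dimension threshold is not explicit. The factors $N_i$ contain circles whose lengths we do not bound from below, so we do not decide whether there is a gap depending on a lower entropy bound.

The construction is based on the radial test of Fang--Li~\cite[Theorem~4.1]{FL}. On a cylinder $\R\times N$, an infinitesimal deformation of Hermite degree $j$ has the form $v=H_j(y)\eta$, where $\eta$ is an eigentensor of the stability operator $\cL_N$ with eigenvalue $j/2$. Fang--Li pair the second variation of the shrinker equation with the single tensor $2(y^2-2)\Ric_{g_N}$. When $N$ is Einstein, $v$ contributes a fixed negative multiple of $j^2\|v\|^2$, so no two contributions can cancel.

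We compute this pairing when $N$ is not Einstein. If the potential $f$ of $N$ has weighted mean zero, the contribution of $v$ becomes the same multiple of
\begin{equation}\label{eq:intro-radial}
 j\int(j+f)|v|^2\,\dd\bar\mu;
\end{equation}
see Theorem~\ref{thm:radial} for the cases $j=1,2$ that we need. The Ricci tensor always gives a deformation with $j=2$, and its sign is decided by a third moment:
\[
 \int_N(2+f)|\Ric|^2\,\dd\mu_N=\frac12\Bigl(\dim N-\int_Nf^3\,\dd\mu_N\Bigr).
\]
If this number is negative, the Ricci direction can cancel a direction of degree one. When $\cL_N$ has an eigenvalue $1/2+\delta$ with $\delta>0$ small, the obstruction equations then have a nondegenerate solution of size comparable to $\delta$.

Two constructions turn this observation into Theorem~\ref{thm:main}. First, we find compact shrinkers with a large third moment on $\CP^5\times F^k$, where $F$ is a homogeneous circle bundle. They bifurcate from an Einstein product along the first eigenfunctions of $\CP^5$; related second-order computations appear in Kr\"oncke~\cite{Kroencke} and Sun--Zhu~\cite{SunZhu}. As in Wang--Ziller~\cite{WZ}, the slopes of the circle bundle form a dense set of parameters, which allows $\delta\to0$ in a fixed dimension. The use of a high-dimensional fiber to produce a weight goes back to \cite[Section~6]{Perelman} and~\cite{Lott}. For a compact non-K\"ahler shrinker obtained by a different method, see Buttsworth--Wood~\cite{BW}.

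Second, we solve the soliton equation on all of $\R\times N$. The solution is close to $\dd y^2+(1+\alpha y^2)g_N$ with $\alpha$ comparable to $\delta$. This is the neckpinch profile of Angenent--Knopf~\cite{AK}, here with $\alpha$ independent of time. We estimate the error through the associated self-similar flow, the viewpoint used for conical ends by Kotschwar--Wang~\cite{KW}.

Section~\ref{sec:radial} computes the radial obstruction. Section~\ref{sec:compact} constructs the compact factors. Section~\ref{sec:global} solves the equation on the cylinder and proves Theorem~\ref{thm:main}.

\section{The radial test for a non-Einstein factor}\label{sec:radial}

\subsection{Operators and identities}

For a metric $g$, a vector field $X$, and a symmetric tensor $h$, set
\[
 \cS(g,X)=g-2\Ric_g-L_Xg,\qquad
 \beta_g(h)=\Bigl(\Div_gh-\frac12\dd\Tr_gh\Bigr)^\sharp.
\]
With $\mathsf B=\frac12\mathrm{Id}-\Ric-\nabla X$ and $\Rm(h)_{ij}=R_{ikjl}h^{kl}$, the variation formula for the Ricci tensor gives
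\begin{equation}\label{eq:DS}
 \DD\cS_{(g,X)}[h,Z]=\Delta h-\nabla_Xh+2\Rm(h)
 +h(\mathsf B\,\cdot,\cdot)+h(\cdot,\mathsf B\,\cdot)-L_{Z+\beta_g(h)}g.
\end{equation}
We shall solve $\cS(g,X)=0$ without requiring $X$ to be a gradient. This suffices by a theorem of Naber~\cite[Theorem~1.2]{Naber}, due to Perelman in the compact case: \emph{if $g$ is complete with bounded curvature, $X$ is complete, and $\cS(g,X)=0$, then $\cS(g,\nabla f)=0$ for some smooth $f$.}

Let $(N^m,g_N,f)$ be a closed connected shrinker. Let $\mu_N$ be the probability measure proportional to $e^{-f}\dd V$, and normalize $f$ by $\int_Nf\,\dd\mu_N=0$. Write $\Delta_f=\Delta-\nabla_{\nabla f}$, $\Div_fh=\Div h-h(\nabla f,\cdot)$, and $\cL_N=\Delta_f+2\Rm$. On vector fields and one-forms put $\mathcal A=\Delta_f+\frac12$. We use the standard identities
\begin{equation}\label{eq:identities}
\begin{gathered}
 \Delta_ff=-f,\qquad \mathrm R+|\nabla f|^2=f+\frac m2,\qquad
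 \Delta_f\mathrm R=\mathrm R-2|\Ric|^2,\\
 \dd\mathrm R=2\Ric(\nabla f,\cdot),\qquad \Div_f\Ric=0,\qquad \cL_N\Ric=\Ric,
\end{gathered}
\end{equation}
and the commutation formulas
\begin{equation}\label{eq:commute}
 \cL_NL_Ug_N=L_{\mathcal AU}g_N,\qquad
 \Div_f\cL_N=\mathcal A\Div_f,\qquad
 \mathcal A\nabla u=\nabla(\Delta_f+1)u;
\end{equation}
see \cite{CaoZhu,CM}. In particular, $\cL_N\nabla^2f=0$.

\begin{lemma}\label{lem:moment}
We have $2\int_N(2+f)|\Ric|^2\,\dd\mu_N=m-\int_Nf^3\,\dd\mu_N$.
\end{lemma}
\begin{proof}
Integrating the equation for $\mathrm R$ against $1$ and $f$ gives $2\int|\Ric|^2=\int\mathrm R$ and $\int f|\Ric|^2=\int f\mathrm R$. Moreover, $\int|\nabla f|^2=\int f^2$ and $\int f|\nabla f|^2=\frac12\int f^3$. Hence $\int\mathrm R=\frac m2-\int f^2$ and $\int f\mathrm R=\int f^2-\frac12\int f^3$. Add these two equalities.
\end{proof}

\subsection{Admissible families}\label{sec:admissible}

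\begin{definition}\label{def:admissible}
Consider a family of closed connected $m$-dimensional shrinkers $N$, each with a compact group $G$ of isometries. The family is \emph{admissible} if there is $c_0\in(0,1/8)$ such that the following hold.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item The diameter, and $\sup_N(|\nabla^l\Rm|+|\nabla^lf|)$ for each $l\ge0$, are uniformly bounded.
\item On $G$-invariant symmetric two-tensors, $\cL_N\le5/4$. Its only eigenvalues within distance $c_0$ of $\{0,\frac12,1\}$ are $0$, $\frac12+\delta$, and $1$, where $0<\delta<c_0$, and these are simple. On $G$-invariant one-forms, $-\Delta_f\ge c_0$.
\item If $\eta$ is an invariant eigentensor for $\frac12+\delta$ with $\int_N|\eta|^2\dd\mu_N=1$, then
\[
 \fc_1:=\int_N(1+f)|\eta|^2\,\dd\mu_N\ge c_0,\qquad
 \fc_2:=\int_N(2+f)|\Ric|^2\,\dd\mu_N\le-c_0.
\]
\end{enumerate}
\end{definition}

In the rest of this section and in Section~\ref{sec:global}, $N$ belongs to a fixed admissible family, all tensors are $G$-invariant, and constants depend only on the family. We do not assume a lower volume bound. H\"older norms and Schauder estimates are therefore taken after lifting by the exponential map to tangent balls of a fixed radius. The elliptic and parabolic mean value inequalities hold for the probability measure $\mu_N$ with uniform constants, by~\cite{SC} and volume comparison. In particular, $\eta$ is uniformly bounded in every $C^l$ norm.

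Since $\mathcal A\le\frac12$, equation~\eqref{eq:commute} gives $\Div_f\eta=0$. Lemma~\ref{lem:moment} gives $\int f^3>m$, so $\int|\nabla^2f|^2=\frac12\int f^2$ has a positive lower bound. The eigenspaces for $0$ and $1$ are spanned by $\nabla^2f$ and $\Ric$.

\subsection{The quadratic obstruction}

On $\R\times N$ put
\[
 \bar g=\dd y^2+g_N,\qquad \bar X=\frac y2\partial_y+\nabla f,\qquad
 \dd\gamma=(4\pi)^{-1/2}e^{-y^2/4}\dd y,\qquad \dd\bar\mu=\dd\gamma\,\dd\mu_N.
\]
Let $\Delta_E=\partial_y^2-\frac y2\partial_y$. The stability operator of the product is $\bar\cL=\Delta_E+\cL_N$, where $\cL_N$ acts as $\Delta_f$ on the mixed and $\dd y^2$ components. Brackets $\langle\cdot,\cdot\rangle_{\bar\mu}$ denote the $L^2(\bar g,\bar\mu)$ product, and differentials of $\cS$ without a subscript are taken at $(\bar g,\bar X)$. Set
\[
 u_*=y^2-2,\qquad v_1=y\eta,\qquad v_2=2u_*\Ric.
\]
These tensors have zero weighted divergence, $\bar\cL v_1=\delta v_1$, and $\bar\cL v_2=0$. By \eqref{eq:DS}, every $(h,Z)$ with derivatives of polynomial growth satisfies
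\begin{equation}\label{eq:cokernel}
 \langle\DD\cS[h,Z],v_1\rangle_{\bar\mu}=\delta\langle h,v_1\rangle_{\bar\mu},\qquad
 \langle\DD\cS[h,Z],v_2\rangle_{\bar\mu}=0.
\end{equation}
The variations $\xi_j=(v_j,-\beta_{\bar g}(v_j))$ satisfy $\DD\cS[\xi_j]=\bar\cL v_j$. Explicitly,
\[
 \xi_1=\Bigl(y\eta,\ \frac12(\Tr\eta)\partial_y-y\beta_{g_N}(\eta)\Bigr),\qquad
 \xi_2=(2u_*\Ric,\ 2y\mathrm R\,\partial_y).
\]
It is convenient to replace $\xi_2$ by a warped variation. For $U=u_*\nabla f-2yf\partial_y$ one has
\[
 L_U\bar g=2u_*\nabla^2f-4f\,\dd y^2,\qquad
 L_U\bar X=-y^2\nabla f+2y|\nabla f|^2\partial_y.
\]
Thus
\begin{equation}\label{eq:xistar}
 \xi_*:=\xi_2+L_U(\bar g,\bar X)
 =\bigl(u_*g_N-4f\,\dd y^2,\ -y^2\nabla f+y(2f+m)\partial_y\bigr),\qquad
 \DD\cS[\xi_*]=0.
\end{equation}

\begin{theorem}\label{thm:radial}
For $\xi=\alpha\xi_*+s\xi_1$, we have
\begin{align*}
 \tfrac12\langle\DD^2\cS[\xi,\xi],v_2\rangle_{\bar\mu}
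 &=-64\fc_2\alpha^2-2\fc_1s^2+O\bigl(\delta(\alpha^2+s^2)\bigr),\\
 \tfrac12\langle\DD^2\cS[\xi,\xi],v_1\rangle_{\bar\mu}
 &=-4\fc_1\alpha s+O\bigl(\delta(\alpha^2+s^2)\bigr).
\end{align*}
\end{theorem}
\begin{proof}
Write $Q(\xi,\xi';v)=\langle\DD^2\cS[\xi,\xi'],v\rangle_{\bar\mu}$, and let $\equiv$ denote equality up to $O(\delta)$. All variations grow polynomially. They may be cut off in $y$ before differentiating, and the resulting errors vanish in the limit because of the Gaussian weight.

Differentiating the identity $\DD\cS_{(g,X)}[L_U(g,X)]=L_U\cS(g,X)$ gives
\[
 \DD^2\cS[L_U(\bar g,\bar X),\xi']=L_U\DD\cS[\xi']-\DD\cS[L_U\xi'].
\]
By \eqref{eq:cokernel}, it follows that $Q(\xi_*,\xi';v_j)\equiv Q(\xi_2,\xi';v_j)$ for $\xi'\in\{\xi_1,\xi_2,\xi_*\}$.

Next we use the entropy at fixed density, as in~\cite{FL}. Define $f_g$ by $e^{-f_g}\dd V_g=\dd\bar\mu$ and set $\mathscr W(g)=\int(\mathrm R_g+|\nabla f_g|^2+f_g)\,\dd\bar\mu$. Perelman's formula reads
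\[
 2\,\DD\mathscr W_g[v]=\int\langle\cS(g,\nabla^gf_g),v\rangle_g\,\dd\bar\mu.
\]
The derivative of $g\mapsto(g,\nabla^gf_g)$ at $\bar g$ in the direction $v_i$ is $\xi_i$. Differentiate the formula twice. Derivatives of the pairing multiply $\cS=0$ or $\DD\cS[\xi_i]=O(\delta)$, and the second derivative of $\nabla^gf_g$ contributes nothing by \eqref{eq:cokernel}. Therefore $Q(\xi_i,\xi_j;v_l)\equiv2\,\DD^3\mathscr W[v_i,v_j,v_l]$, and in particular
\begin{equation}\label{eq:symmetry}
 Q(\xi_1,\xi_1;v_2)\equiv Q(\xi_*,\xi_1;v_1).
\end{equation}

It remains to compute $Q(\xi_*,\xi_j;v_j)$. Let $(g_\alpha,X_\alpha)=(\bar g,\bar X)+\alpha\xi_*$, so that
\[
 g_\alpha=(1-4\alpha f)\dd y^2+(1+\alpha u_*)g_N,
\]
and let $h_\alpha=(1+\alpha u_*)v_j$. By \eqref{eq:cokernel},
\[
 Q(\xi_*,\xi_j;v_j)\equiv\Bigl\langle\partial_\alpha\big|_{0}\,
 \DD\cS_{(g_\alpha,X_\alpha)}[h_\alpha,-\beta_{g_\alpha}(h_\alpha)],v_j\Bigr\rangle_{\bar\mu}.
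\]
Apply \eqref{eq:DS}. The symmetric part of $\mathsf B$ is $\frac12\cS(g_\alpha,X_\alpha)=O(\alpha^2)$. Its skew part contributes a commutator with $v_j$, which is pointwise orthogonal to $v_j$.

Rescale a product orthonormal frame to be $g_\alpha$-orthonormal. The components of $h_\alpha$ are then those of $v_j$. The connection differs from the product connection by terms of order $\alpha$ that exchange $TN$ and $\partial_y$, and these terms change the $NN$ component of $\Delta h_\alpha-\nabla_{X_\alpha}h_\alpha$ only by $O(\alpha^2)$. Consequently, up to $O(\alpha^2)$, the $NN$ block of $\Delta-\nabla_{X_\alpha}+2\Rm$ is
\[
 (1+4\alpha f)\partial_y^2+m\alpha y\partial_y+(1-\alpha u_*)(\Delta_{g_N}+2\Rm_{g_N})
 -2\alpha\bar\nabla_{\nabla f}-\bar\nabla_{X_\alpha}.
\]
By \eqref{eq:xistar}, its derivative at $\alpha=0$ is
\[
 4f\Delta_E-u_*\cL_N.
\]
Now $\Delta_Ev_j=-\frac j2v_j$, $\cL_Nv_j\equiv\frac j2v_j$, and $\int u_*|v_j|^2\dd\bar\mu=4j\int|v_j|^2\dd\bar\mu$. Hence
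\[
 Q(\xi_*,\xi_j;v_j)\equiv-2j\int(j+f)|v_j|^2\,\dd\bar\mu,
\]
which gives \eqref{eq:intro-radial}. Since $\int y^2\dd\gamma=2$ and $\int u_*^2\dd\gamma=8$, the right side equals $-4\fc_1$ for $j=1$ and $-128\fc_2$ for $j=2$. The terms containing an odd number of the entries $\xi_1,v_1$ vanish by the reflection $y\mapsto-y$. Together with \eqref{eq:symmetry}, this proves both formulas.
\end{proof}

\section{Compact factors with an indefinite obstruction}\label{sec:compact}

This section proves the following existence statement.

\begin{theorem}\label{thm:compact}
For every sufficiently large integer $k$ there is an admissible sequence of simply connected shrinkers of dimension $10+11k$ along which $\delta\to0$.
\end{theorem}

\subsection{A family of homogeneous fibers}

Regard $\mathbb S^7\subset\mathbb H^2$ and $\mathbb S^3\subset\mathbb H$ as Hopf circle bundles under right multiplication. Write the unit metric on $\mathbb S^7$ as $\theta_0^2+\sigma_1+\sigma_2$, where $\sigma_1$ and $\sigma_2$ are the vertical and horizontal parts for $\CP^3\to\mathbb S^4$. Write the unit metrics on two copies of $\mathbb S^3$ as $\theta_i^2+\sigma_i$, $i=3,4$. For positive rational $q=(q_3,q_4)$, let $T_q$ be the connected two-torus in the Hopf three-torus that is annihilated by $\theta=\theta_0+q_3\theta_3+q_4\theta_4$. Then
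\[
 F_q=(\mathbb S^7\times\mathbb S^3\times\mathbb S^3)/T_q
\]
is a simply connected circle bundle over $\CP^3\times\mathbb S^2\times\mathbb S^2$. The form $\theta$ descends to $F_q$, and its period on a fiber is at most $2\pi$. Put $\sigma_0=\theta^2$. The ranks of $\sigma_0,\dots,\sigma_4$ are
\[
 (n_0,\dots,n_4)=(1,2,4,2,2).
\]
Let $G_F$ be generated by $\mathrm{Sp}(2)\times\mathrm{Sp}(1)^2$, the circle action, and right multiplication by the quaternion $\mathbf j$, which reverses $\theta$. The five isotropy summands are nontrivial, irreducible, and inequivalent. Hence $F_q$ has no nonzero invariant one-form, and its invariant metrics are $\sum x_i\sigma_i$. O'Neill's formula gives
\begin{equation}\label{eq:scalar}
 \mathrm R=\frac8{x_1}+\frac{48}{x_2}+\frac8{x_3}+\frac8{x_4}
 -\frac{8x_1}{x_2^2}-\frac{2x_0}{x_1^2}-\frac{4x_0}{x_2^2}
 -\frac{2q_3^2x_0}{x_3^2}-\frac{2q_4^2x_0}{x_4^2}.
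\end{equation}
We use this expression for all real $q_3,q_4\ge0$. Let $P_i$ be the term proportional to $1/x_i$, with $P_0=0$, and let $-w_{ab}$ be the term proportional to $x_a/x_b^2$. The Ricci eigenvalues are $\varrho_i=-n_i^{-1}x_i\partial_{x_i}\mathrm R$, so the Einstein equation $\varrho_i=\frac12$ is
\begin{equation}\label{eq:einstein}
 P_i+\sum_bw_{ib}-2\sum_aw_{ai}=\frac{n_i}2.
\end{equation}
For $t\in(\frac15,\frac12)$ and small $\omega\ge0$, substitution shows that \eqref{eq:einstein} is solved by
\begin{gather*}
 P_1=\frac{1+t}{t(3+t+t^2)},\qquad P_2=6tP_1,\qquad P_i=1+2w_{0i}\quad(i=3,4),\\
 w_{01}=\frac{1-2t}{2t(3+t+t^2)},\qquad w_{02}=2t^2w_{01},\qquad w_{12}=t^2P_1,\\
 w_{03}=\frac{(5t-1)(1+t^2)}{2t(3+t+t^2)}-\omega,\qquad w_{04}=\omega.
\end{gather*}
These values are realized by $x_1=8/P_1$, $x_2=x_1/t$, $x_0=w_{01}x_1^2/2$, and $x_i=8/P_i$, $q_i^2=w_{0i}x_i^2/(2x_0)$ for $i=3,4$. We call $(t,\omega)$ \emph{rational} if $q_3$ and $q_4$ are positive rational numbers.

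Give $\R^5$ the norm $|\psi|^2=\sum n_i\psi_i^2$, and set
\[
 u(\psi)=\frac12\mathrm R(x_0e^{2\psi_0},\dots,x_4e^{2\psi_4})+\frac12\sum n_i\psi_i.
\]
The gradient of $u$ has components $\frac12-\varrho_i$. Let $\mathsf M$ be the Hessian of $u$ at $0$.

\begin{lemma}\label{lem:fiber}
There are a compact interval $I\subset(\frac15,\frac12)$ and $\omega_1,c>0$ with the following properties. On $I\times[0,\omega_1]$, the operator $\mathsf M$ has a smooth orthonormal eigenbasis $e_0,\dots,e_4$, with $e_0=(1,\dots,1)/\sqrt{11}$ and eigenvalues
\[
 1,\qquad 1-\nu,\qquad m_2\in[0.6,1-c],\qquad m_3\in[0.45,0.55],\qquad m_4\le-1.
\]
Here $\nu\ge0$, with equality exactly when $\omega=0$. We have $m_3>0.53$ at one endpoint of $I$ and $m_3<0.47$ at the other. The rational parameters are dense.
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:scalar} twice and eliminating $P_i$ by \eqref{eq:einstein} gives
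\[
 \langle\mathsf M\psi,\psi\rangle=|\psi|^2-4\sum w_{ab}(\psi_a-\psi_b)^2.
\]
Let $0=\Lambda_0\le\dots\le\Lambda_4$ be the eigenvalues of $1-\mathsf M$. This is the Laplacian of a weighted graph, which is connected for $\omega>0$ and has two components for $\omega=0$. Since $\sum_bw_{0b}=\frac12$, testing with $(1,0,0,0,0)$ gives $\Lambda_4\ge2$.

Let $\omega=0$, and take $\psi_0=2w_{03}$, $\psi_1=\psi_2=0$, $\psi_3=1$. The quadratic form of $1-\mathsf M$ equals $2\psi_0(1-\psi_0)\le\frac12$, while the squared distance of $\psi$ from its kernel is at least $\frac32$. Thus $0<\Lambda_2\le\frac13$.

The weights extend continuously to $t=\frac15$ and $t=\frac12$. At $t=\frac15$ we have $w_{03}=0$ and $w_{02}+w_{12}=\frac19$, so the test space $\{\psi_0=\psi_1\}$ gives $\Lambda_3\le\frac7{27}$. At $t=\frac12$ the only nonzero weights are $w_{12}=\frac15$ and $w_{03}=\frac12$, and the spectrum is $0,0,0,\frac35,3$. Choose $I$ so that $\Lambda_3(\cdot,0)$ maps $I$ into $[0.46,0.54]$ and takes the two extreme values at its endpoints. For small $\omega_1$ the eigenvalues on $e_0^\perp$ are simple, and the spectral assertions follow.

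Finally, $(q_3^2,q_4^2)$ is a rational function of $(t,\omega)$. On $\{\omega=0\}$ its Jacobian is $\partial_t(q_3^2)\,\partial_\omega(q_4^2)$. The second factor is positive, and $q_3^2$ is nonconstant because it tends to zero as $t\downarrow\frac15$. Hence $q$ is a local diffeomorphism on a dense open set, which proves density.
\end{proof}

\subsection{Reduction to the base}

Let $g_0$ be the Fubini--Study metric on $\CP^5$ with $\Ric=g_0/2$. Let $G_0$ be generated by $\mathrm U(1)\times\mathrm U(1)\times\mathrm U(2)\times\mathrm U(2)$ and complex conjugation. All objects on $\CP^5$ below are $G_0$-invariant. There is no nonzero invariant Killing field for $g_0$, because conjugation acts by $-1$ on the block-scalar elements of $\mathfrak{su}(6)$. By Korn's inequality the same holds for every metric $C^1$-close to $g_0$.

For rational parameters consider
\[
 N=\CP^5\times F_q^k,\qquad G=G_0\times(G_F^k\rtimes S_k),\qquad \epsilon=k^{-1/2}.
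\]
An invariant metric $g_N$ consists of a metric $g$ on $\CP^5$ and the metric $\sum x_ie^{2\epsilon\Psi_i}\sigma_i$ on each copy of $F_q$, where $\Psi:\CP^5\to\R^5$. Invariant vector fields are tangent to $\CP^5$. Write
\[
 \Psi=\sum\Psi^ae_a,\qquad T=\sum\dd\Psi^a\otimes\dd\Psi^a,\qquad
 u_\epsilon(\Psi)=\epsilon^{-2}\bigl(u(\epsilon\Psi)-u(0)\bigr).
\]
Up to a constant, the logarithm of the fiber volume is $\ell=\sqrt{11k}\,\Psi^0$. The Ricci tensor of $g_N$ equals $\Ric_g-\nabla^2\ell-T$ on the base and has eigenvalue $\varrho_i-\epsilon(\Delta\Psi_i+\langle\nabla\ell,\nabla\Psi_i\rangle)$ on the $i$th summand. Its other components vanish by invariance. Thus $\cS(g_N,X+\nabla\ell)=0$ is equivalent to
\begin{equation}\label{eq:system}
 g-2\Ric_g+2T-L_Xg=0,\qquad \Delta\Psi-X\Psi+\nabla u_\epsilon(\Psi)=0.
\end{equation}
This system makes sense for all $(t,\omega)$, and $\nabla u_\epsilon(\Psi)=\mathsf M\Psi+O(\epsilon|\Psi|^2)$.

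If $X=\nabla V$ solves \eqref{eq:system}, then $f=V+\ell$ up to a constant, and $\mu_N$ projects to a multiple of $e^{-V}\dd V_g$. An invariant symmetric tensor on $N$ is a variation $(h,\zeta)$ of $(g,\Psi)$, with squared length $|h|^2+4|\zeta|^2$. By \eqref{eq:DS}, the operator $\cL_N$ is the linearization of \eqref{eq:system} when $X$ varies by $-\beta_g(h)+2\sum\zeta^a\nabla\Psi^a$. This gives
\begin{equation}\label{eq:L}
 \cL_N\begin{pmatrix}h\\ \zeta\end{pmatrix}=
 \begin{pmatrix}
 \Delta_Vh+2\Rm(h)-h\circ T-T\circ h-4\sum\zeta^a\nabla^2\Psi^a\\[2pt]
 \Delta_V\zeta+\nabla^2u_\epsilon(\Psi)\zeta-\langle h,\nabla^2\Psi\rangle
 -2\sum\zeta^a\langle\nabla\Psi^a,\nabla\Psi\rangle
 \end{pmatrix}.
\end{equation}

\subsection{Bifurcation from the Einstein product}

We recall three facts about $(\CP^5,g_0)$. The first nonzero eigenvalue of $-\Delta$ on functions is $1$. On vector fields $\Delta+\frac12\le0$, and its kernel is spanned by Killing fields and gradients of first eigenfunctions. Finally, $\cL_0=\Delta+2\Rm$ is negative definite on transverse traceless tensors; see Koiso~\cite{Koiso} and also~\cite{Kroencke}. Let $E$ be the space of invariant first eigenfunctions. It follows that the only nonnegative eigenvalues of $\cL_0$ on invariant tensors are $1$ and $0$, with eigenspaces $\R g_0$ and $Eg_0\oplus\nabla^2E$.

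The space $E$ is three-dimensional. We identify the function $4\sum A_{ii}|z_i|^2/|z|^2$ with the traceless block-scalar matrix $A$. For diagonal traceless matrices, the averages of products of two and three such functions are $\frac8{21}\Tr(AB)$ and $\frac8{21}\Tr(ABC)$. Hence the orthogonal projection onto $E$ of a product of functions is $A*B$, the traceless part of the matrix $AB$. In the basis
\[
 \pp=\diag(-2,-2,1,1,1,1),\quad \qq=\sqrt3\diag(1,-1,0,0,0,0),\quad
 \zz=\sqrt3\diag(0,0,1,1,-1,-1)
\]
we have
\begin{equation}\label{eq:table}
 \pp*\pp=\qq*\qq=-\pp,\quad \zz*\zz=\pp,\quad \pp*\qq=-2\qq,\quad \pp*\zz=\zz,\quad \qq*\zz=0.
\end{equation}
Set $A_1=\pp+\qq$, $A_2=\qq-\pp$, and $A_3=2\zz$. Then $\Tr A_2^3=48$, and the operator $A_1*$ on $E$ has eigenvalues $0,1,-3$.

From now on $(t,\omega)\in I\times[\omega_0,2\omega_0]$, where $\omega_0>0$ is small, and $k$ is so large that $\epsilon\le\nu^4$ on this rectangle. The constants in the $O$-terms of this section are independent of $\omega_0$ and $k$.

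\begin{proposition}\label{prop:bifurcation}
System \eqref{eq:system} has a solution with $X=\nabla V$, depending continuously on $(t,\omega)$ in $C^\infty$, such that in every fixed $C^l$ norm
\begin{equation}\label{eq:expansion}
\begin{gathered}
 g=(1+\nu A_1)g_0+O(\nu^2),\qquad V=4\nu A_1+O(\nu^2),\\
 \Psi=2\nu(A_2e_0+A_3e_1)+O(\nu^2),\qquad \Psi^3=O(\epsilon\nu^2).
\end{gathered}
\end{equation}
Every solution of the linearization of \eqref{eq:system} there is a Lie derivative $L_U(g,\Psi,X)$.
\end{proposition}
\begin{proof}
Write $g=g_0+h$. We impose the gauge
\begin{equation}\label{eq:gauge}
 X=\nabla^{g_0}\varphi-\beta_{g_0}(h)\ \text{ for some }\varphi\in E,\qquad h\perp\mathring\nabla^2E,
\end{equation}
where $\mathring\nabla^2$ is the trace-free Hessian of $g_0$. The system becomes an elliptic equation for $(h,\Psi)\in C^{2,1/2}$ and $\varphi\in E$. Its linearization at zero is
\[
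 (h,\varphi,\Psi)\longmapsto\bigl(\cL_0h-2\nabla^2\varphi,\ (\Delta+\mathsf M)\Psi\bigr).
\]
When $\nu=0$, the kernel consists of $h=2\phi g_0$, $\varphi=0$, $\Psi=\chi_0e_0+\chi_1e_1$ with $\mathbf b=(\phi,\chi_0,\chi_1)\in E^3$. The cokernel is spanned by $Ee_0$, $Ee_1$, and the divergence-free tensors $\kappa_\varphi=\varphi g_0+2\nabla^2\varphi$, $\varphi\in E$. Lyapunov--Schmidt reduction solves the complementary equations with a correction $O(|\mathbf b|^2)$.

The tensors $\kappa_\varphi$ annihilate the linearization of the first equation in arbitrary directions $(h,X)$. We may therefore compute the quadratic terms using $g=e^{2\phi}g_0$ and $X=8\nabla^g\phi$. For this pair the left sides of \eqref{eq:system} are
\[
 (e^{2\phi}-1+2\Delta_{g_0}\phi)g_0+16\,\dd\phi\otimes\dd\phi+2T,\qquad
 e^{-2\phi}\Delta_{g_0}\Psi+\nabla u_\epsilon(\Psi).
\]
For $\varphi,\chi\in E$, integration by parts gives
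\[
 \int\varphi|\nabla\chi|^2=\frac12\int\varphi\chi^2,\qquad
 \int\nabla^2\varphi(\nabla\chi,\nabla\chi)=\frac14\int\varphi\chi^2.
\]
Thus $\int\kappa_\varphi(\nabla\chi,\nabla\chi)=\int\varphi\chi^2$. Also $\Tr\kappa_\varphi=8\varphi$. The reduced equations are consequently
\[
 2\phi*\chi_0=0,\qquad 2\phi*\chi_1-\nu\chi_1=0,\qquad
 16\phi*\phi+\chi_0*\chi_0+\chi_1*\chi_1=0,
\]
up to errors $O((\epsilon+|\mathbf b|)|\mathbf b|^2)$ with derivatives $O((\epsilon+|\mathbf b|)|\mathbf b|)$. Substitute $\mathbf b=\nu(\frac12B_1,2B_2,2B_3)$ and divide by $\nu^2$. Up to an error $O(\nu)$ in $C^1$, we obtain
\begin{equation}\label{eq:algebra}
 B_1*B_2=0,\qquad B_1*B_3=B_3,\qquad B_1*B_1+B_2*B_2+B_3*B_3=0.
\end{equation}
By \eqref{eq:table}, $(A_1,A_2,A_3)$ solves \eqref{eq:algebra}.

This solution is nondegenerate. If the variations of $B_1,B_2,B_3$ have coordinates $a_i,b_i,c_i$ in the basis $\pp,\qq,\zz$, the linearized equations are
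\begin{align*}
 -(b_1+b_2)(\pp+2\qq)+(a_1-a_2)(\pp-2\qq)+(b_3-a_3)\zz&=0,\\
 (2a_3-2c_1-c_2)\pp-(2c_1+3c_2)\qq+2a_1\zz&=0,\\
 -(a_1+a_2)(\pp+2\qq)+(b_1-b_2)(\pp-2\qq)+2c_3\pp+(a_3-b_3+2c_1)\zz&=0.
\end{align*}
The first two give $a_1=a_2=0$, $b_2=-b_1$, and $b_3=a_3$. The third then gives $b_1=c_3=c_1=0$, and the second gives $c_2=a_3=0$. The implicit function theorem and elliptic regularity yield a continuous family of smooth solutions, at which the gauged linearization is injective. Since $\Delta-X+m_3$ is invertible and $(\Delta-X+m_3)\Psi^3=O(\epsilon\nu^2)$, we have $\Psi^3=O(\epsilon\nu^2)$.

For rational parameters, $g_N$ has a potential $f$, which is unique up to a constant and hence invariant. Then $X+\nabla\ell-\nabla f$ is an invariant Killing field, so it vanishes. By density and continuity, $X$ is dual to a closed form for all parameters. Thus $X=\nabla V$, and \eqref{eq:expansion} follows.

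Finally, consider the effect of a Lie derivative on the gauge \eqref{eq:gauge}:
\[
 U\longmapsto\bigl([U,X]+\beta_{g_0}(L_Ug)\bmod\nabla^{g_0}E,\ \
 \operatorname{pr}_{\mathring\nabla^2E}L_Ug\bigr).
\]
At $(g,X)=(g_0,0)$ its first entry is $(\Delta+\frac12)U$, whose invariant kernel is $\nabla^{g_0}E$. The map is therefore an isomorphism from $C^{3,1/2}$ to $(C^{1,1/2}/\nabla^{g_0}E)\times\mathring\nabla^2E$, and it remains one for small $\nu$. Any linearized solution can thus be put in the gauge by adding a Lie derivative, after which it vanishes.
\end{proof}

\subsection{The spectrum of the compact factor}

For all parameters, define $\cL_N$ by \eqref{eq:L}. Likewise, $f$, $\Ric_{g_N}$, and $\mathcal A$ are given by formulas on $\CP^5$. Self-adjointness and the identities \eqref{eq:identities}--\eqref{eq:commute} hold for rational parameters, and hence for all parameters by continuity.

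\begin{proposition}\label{prop:spectrum}
If $\omega_0$ is small, then $\cL_N\le5/4$, and $0$ and $1$ are simple eigenvalues. There is exactly one eigenvalue $\lambda$ in $[0.42,0.58]$, and it is simple. If $\eta$ is its unit eigentensor, then
\[
 \lambda=m_3+O(\epsilon\nu),\qquad \int f|\eta|^2\dd\mu_N=O(\nu^2),\qquad
 \int f^3\dd\mu_N>10+11k.
\]
\end{proposition}
\begin{proof}
The coefficients of $\cL_N$ differ by $O(\nu)$ from those of $\cL_0\oplus(\Delta+\mathsf M)$. Thus $\cL_N$ has three eigenvalues $1+O(\nu)$ and one eigenvalue near each of $m_2$ and $m_3$. All other eigenvalues are at most $C\nu$. This proves the upper bound and the simplicity of $\lambda$.

\emph{The eigenvalue $1$.} One of the three eigenvalues near $1$ belongs to $\Ric_{g_N}$ and equals $1$. By \eqref{eq:L} and \eqref{eq:expansion}, the pair $H=(-4\nabla^2\Psi^1,e_1)$ satisfies $\cL_NH=(1-\nu)H+O(\nu^2)$. A second eigenvalue is therefore less than $1$. For the third, put $H_0=(g,0)$ and $H_1=(-2\nabla^2V,\Psi)$. By \eqref{eq:system} and \eqref{eq:L},
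\[
 (\cL_N-1)H_0=(-2\nabla^2V,-\Delta\Psi)=H_1+O(\nu^2),\qquad \cL_NH_1=O(\nu^2).
\]
The first equality gives $\langle(\cL_N-1)H_0,H_0\rangle=-2\int|\nabla V|^2$. Hence
\begin{align*}
 \langle(\cL_N-1)(H_0+H_1),H_0+H_1\rangle
 &=-2\int|\nabla V|^2+\|H_1\|^2+O(\nu^3)\\
 &=4\int|\Psi|^2+O(\nu^3)>0.
\end{align*}
Here we used $2\int|\nabla^2\varphi|^2=\int|\nabla\varphi|^2$ for $\varphi\in E$. The third eigenvalue exceeds $1$, so $1$ is simple.

\emph{The eigenvalue $0$.} If $\cL_NH=0$, Proposition~\ref{prop:bifurcation} gives $H=L_U(g,\Psi)$. By \eqref{eq:commute}, $\mathcal AU$ is an invariant Killing field, so $\mathcal AU=0$. On invariant vector fields $\mathcal A=\Delta_V-T+\frac12$, which has exactly three eigenvalues near zero. By \eqref{eq:commute} they are the three small eigenvalues of $\Delta_V+1$ on functions. Since
\[
 \Delta_V=(1-\nu A_1)\Delta_{g_0}+O(\nu^2),
\]
first-order perturbation theory identifies them, up to $O(\nu^2)$, with the eigenvalues $0,\nu,-3\nu$ of $\nu A_1*$. Thus $\ker\mathcal A=\R\nabla f$ and $\ker\cL_N=\R\nabla^2f$.

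\emph{The two moments.} By \eqref{eq:expansion},
\[
 f=\sqrt{11}\,\epsilon^{-1}\bigl(2\nu A_2+O(\nu^2)\bigr).
\]
Since $\Tr A_2^3>0$ and $\epsilon\le\nu^4$, we obtain $\int f^3\ge c\epsilon^{-3}\nu^3\ge ck/\nu>10+11k$. The pair $\eta_0=(0,e_3/2)$ has pointwise length one, and \eqref{eq:L} gives $\cL_N\eta_0=m_3\eta_0+O(\epsilon\nu)$. Therefore $\lambda=m_3+O(\epsilon\nu)$ and, with a suitable sign, $\|\eta-\eta_0\|_{L^2}=O(\epsilon\nu)$. As $f$ has mean zero,
\[
 \Bigl|\int f|\eta|^2\Bigr|=\Bigl|\int f(|\eta|^2-|\eta_0|^2)\Bigr|
 \le C\frac\nu\epsilon\cdot\epsilon\nu=C\nu^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Fix a small $\omega_0$ and then any sufficiently large $k$. The continuous function $\lambda$ takes values on both sides of $1/2$ on $I\times[\omega_0,2\omega_0]$. Hence the relatively open set $\{\lambda>1/2\}$ has a boundary point at which $\lambda=1/2$. Choose rational parameters in this set converging to that point, and let $N_i$ be the corresponding shrinkers. Then $\delta_i=\lambda-1/2$ is positive and tends to zero.

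In adapted orthonormal frames, the curvature of $N_i$ and its covariant derivatives are continuous functions of $q$, the $x_j$, and the jets of $(g,\Psi)$. The same holds for the derivatives of $f$, with $V$ included. These data converge, and the circle fibers have bounded length. This proves (A1).

At the limiting parameter the spectrum is discrete and $0,\frac12,1$ are simple eigenvalues. Continuity of eigenvalues gives the gap in (A2) for large $i$. An invariant one-form on $N_i$ is pulled back from $\CP^5$, and its covariant derivative on $N_i$ is at least as long as that on the base. Since $\CP^5$ has no nonzero parallel one-form for any metric, the one-form bound follows. Finally, (A3) follows from Proposition~\ref{prop:spectrum}, Lemma~\ref{lem:moment}, and compactness of the parameter rectangle.
\end{proof}

\section{Global construction}\label{sec:global}

\begin{theorem}\label{thm:gluing}
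For every admissible family there are $\delta_0,C>0$ with the following property. If $N$ is a member with $\delta<\delta_0$, then $\R\times N$ carries a smooth solution of $\cS(g,X)=0$ such that $g$ is $C$-bi-Lipschitz to $\dd y^2+(1+\delta y^2)g_N$ and
\begin{gather}
 |\Rm_g|\le\frac C{1+\delta y^2},\qquad \Bigl|X-\frac y2\partial_y\Bigr|_g\le C,\qquad
 \sum_{l=0}^2|\bar\nabla^l(g-\bar g)|\le C\delta(1+|y|)^C,\label{eq:bounds}\\
 \bigl||\nabla y|_g-1\bigr|+|\nabla^2y|_g+\Bigl|Xy-\frac y2\Bigr|\le C\sqrt\delta.\label{eq:almost}
\end{gather}
\end{theorem}

The amplitudes of $\xi_*$ and $\xi_1$ will be close to
\[
 \alpha_0=\frac\delta{2\fc_1},\qquad s_0=\alpha_0\sqrt{-32\fc_2/\fc_1}.
\]
By (A1) and (A3), both are positive and comparable to $\delta$.

\subsection{Self-similar H\"older spaces}

For $\tau>0$ let $D_\tau(x,p)=(x/\sqrt\tau,p)$ on $\R\times N$; thus $x=y$ when $\tau=1$. A family of symmetric tensors is \emph{self-similar} if $h(\tau)=\tau D_\tau^*h(1)$, and a family of vector fields if $Y(\tau)=\tau^{-1}D_\tau^*Y(1)$. For self-similar $g$ and $Y$,
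\begin{equation}\label{eq:flow}
 \cF(g,Y):=\partial_\tau g-2\Ric_g-L_Yg=D_\tau^*\,\cS\Bigl(g(1),\frac y2\partial_y+Y(1)\Bigr).
\end{equation}
Define a length scale and a weight by
\[
 r^2=\tau+\alpha_0x^2,\qquad \rho^2=\frac{\alpha_0(\tau+x^2)}{r^2}\le1.
\]
Let $\check h$ be the tensor obtained from $h$ by dividing by $r$ once for each index tangent to $N$. Its product norm is the norm of $h$ for $\dd x^2+r^2g_N$. If $h$ is self-similar, the components of $\check h$ depend on $(x,\tau)$ only through $x/\sqrt\tau$.

For $x_0\in\R$ put $r_0=r(x_0,1)$ and introduce coordinates by $x=x_0+r_0\hat x$ and $\tau=1+r_0^2\hat\tau$. Let
\[
 \mathcal Q_{x_0}=\{|\hat x|\le1,\ 0\le\hat\tau\le1\}\times N,\qquad
 \mathcal Q'_{x_0}=\{|\hat x|\le2,\ 0\le\hat\tau\le4\}\times N.
\]
On $\mathcal Q'_{x_0}$ the weight $\rho$ is comparable to $\rho(x_0,1)$, and in every $C^l$ norm
\begin{equation}\label{eq:local}
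 r^2/r_0^2=1+\hat\tau+O(\sqrt{\alpha_0}).
\end{equation}
For self-similar $h$ and $l=0,2$, set
\[
 \|h\|_l=\sup_{x_0}\rho(x_0,1)^{-3}\|\check h\|_{C^{l,1/2}(\mathcal Q_{x_0})},
\]
using parabolic H\"older norms in $(\hat x,p,\hat\tau)$. By self-similarity and covering, $\mathcal Q'_{x_0}$ gives an equivalent norm.

\subsection{The linear problem}

Define the model operator $\mathcal P$ by
\[
 (\mathcal Ph)^\vee=(\partial_\tau+\partial_x^2+r^{-2}\cL_N)\check h.
\]
At $\tau=1$ it acts on self-similar tensors as $\Delta_E+r^{-2}\cL_N$. By (A2) and the scalar bound $\lambda_1(N)\ge\frac12$, the spectrum of $\bar\cL$ avoids $(-c_0,c_0)$ on the orthogonal complement of
\[
 K=\operatorname{span}\{v_1,v_2,\nabla^2f,\dd y^2\}.
\]
Fix a nonzero even cutoff $\vartheta(y)\ge0$ supported in $[-1,1]$, and put
\[
 W_3=\vartheta\nabla f,\quad W_4=\vartheta y\partial_y,\qquad
 \Gamma_j=\vartheta v_j\ \ (j=1,2),\qquad \Gamma_j=L_{W_j}\bar g\ \ (j=3,4).
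\]
The matrix of products of the $\Gamma_j$ with the displayed basis of $K$ is diagonal, and its diagonal entries are bounded away from zero. Extend $W_j$ and $r^2\Gamma_j$ self-similarly. For $c\in\R^4$, write $\|(h,c)\|=\|h\|_2+\alpha_0^{-3/2}|c|$.

\begin{proposition}\label{prop:linear}
Let $\alpha_0$ be small. For every $F$ with $r^2F$ self-similar and $\|r^2F\|_0<\infty$, there is a pair $(h,c)$, depending linearly on $F$, such that
\[
 \mathcal Ph=F+\sum c_j\Gamma_j,\qquad \|(h,c)\|\le C\|r^2F\|_0.
\]
\end{proposition}
\begin{proof}
Assume $\|r^2F\|_0=1$ and work first at $\tau=1$. Then $|\check F|\le r^{-2}\rho^3$, so $\|\check F\|_{L^2(\bar\mu)}\le C\alpha_0^{3/2}$. Split $L^2(\bar\mu)=\mathcal H'\oplus\mathcal H''$ into the spectral subspaces $\cL_N\ge-1$ and $\cL_N<-1$. The model operator preserves both, and $K\subset\mathcal H'$.

On $\mathcal H'$, the map $(w,c)\mapsto\bar\cL w-\sum c_j\operatorname{pr}_{\mathcal H'}\Gamma_j$, with $w\perp K$, has a uniformly bounded inverse in the graph norm of $\Delta_E$. We have $\check\Gamma_j=\Gamma_j+O(\alpha_0)$ and
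\[
 \|(r^{-2}-1)\cL_Nw\|_{L^2}\le2\alpha_0\|y^2w\|_{L^2}
 \le C\alpha_0\bigl(\|\Delta_Ew\|_{L^2}+\|w\|_{L^2}\bigr).
\]
A Neumann series therefore determines $c$ and the $\mathcal H'$ component of $\check h$. On $\mathcal H''$, the quadratic form of $-\Delta_E-r^{-2}\cL_N$ is at least
\[
 \int\Bigl(|\partial_yw|^2+\frac{|w|^2}{1+y^2}\Bigr)\dd\bar\mu
 \ge C^{-1}\int\bigl(|\partial_yw|^2+|w|^2\bigr)\dd\bar\mu,
\]
by the Gaussian Poincar\'e inequality. The Lax--Milgram theorem gives the other component. The solution is locally $C^{2,1/2}$ and satisfies
\begin{equation}\label{eq:L2}
 \|\check h\|_{L^2}+\|\partial_y\check h\|_{L^2}+|c|\le C\alpha_0^{3/2}.
\end{equation}

Next let $\mathsf h(y)=\|\check h(y,\cdot)\|_{L^2(\mu_N)}$. Since $\cL_N\le\frac54$,
\[
 \Delta_E\mathsf h+\frac5{4r^2}\mathsf h\ge-\frac{\rho^3}{r^2}
 \qquad\text{where }|y|\ge1\text{ and }\mathsf h>0.
\]
The weight satisfies
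\[
 (\log\rho)'=\frac{(1-\alpha_0)y}{(1+y^2)r^2},\qquad |(\log\rho)''|\le\frac C{(1+y^2)r^2}.
\]
Hence there is a fixed $L\ge5$ such that
\[
 \Delta_E\rho^3+\frac5{4r^2}\rho^3\le-\frac{\rho^3}{8r^2}\qquad\text{for }|y|\ge L.
\]
By \eqref{eq:L2}, there is a uniform $A\ge8$ with $\mathsf h\le A\rho^3$ on $[-L,L]$. The function $z=(\mathsf h-A\rho^3)_+$ lies in $H^1(\gamma)$ and is supported in $\{|y|\ge L\}$. Testing the differential inequality with $z$ gives $\int(z')^2\dd\gamma\le\frac54\int z^2\dd\gamma$. Gaussian integration by parts then yields
\[
 L^2\int z^2\dd\gamma\le\int y^2z^2\dd\gamma\le16\int(z')^2\dd\gamma+4\int z^2\dd\gamma\le24\int z^2\dd\gamma.
\]
Thus $z=0$, and $\mathsf h\le A\rho^3$ everywhere.

Extend $h$ self-similarly. By \eqref{eq:local}, its equation on $\mathcal Q'_{x_0}$ is uniformly parabolic in the time variable $-\hat\tau$. The mean value inequality turns the bound for $\mathsf h$ into a pointwise bound, and interior Schauder estimates give $\|h\|_2\le C$.
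\end{proof}

\subsection{The approximate solution}

Let $\varsigma\in(0,\frac12)$ be a small constant to be fixed below, and consider parameters with
\begin{equation}\label{eq:square}
 |\alpha/\alpha_0-1|\le\varsigma,\qquad |s/s_0-1|\le\varsigma.
\end{equation}
With $r_\alpha^2=\tau+\alpha x^2$, define the self-similar pair
\begin{align*}
 g_{\alpha,s}&=(1-4\alpha f)\dd x^2+(r_\alpha^2-2\alpha\tau)g_N+sxr_\alpha\eta,\\
 Y_{\alpha,s}&=\frac{\nabla f+\alpha x(2f+m)\partial_x}{r_\alpha^2}
 +\frac{s\Tr\eta}{2r_\alpha}\partial_x-\frac{sx}{r_\alpha^3}\beta_{g_N}(\eta).
\end{align*}
At $\tau=1$, with derivatives of any fixed order,
\begin{equation}\label{eq:first-order}
 \Bigl(g_{\alpha,s},\frac y2\partial_y+Y_{\alpha,s}\Bigr)
 =(\bar g,\bar X)+\alpha\xi_*+s\xi_1+O\bigl(\alpha^2(1+|y|)^C\bigr).
\end{equation}

\begin{lemma}\label{lem:error}
We have $\|r^2\cF(g_{\alpha,s},Y_{\alpha,s})\|_0\le C\sqrt{\alpha_0}$.
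\end{lemma}
\begin{proof}
Replacing $r$ by $r_\alpha$ changes the norm by a bounded factor. Put $b=\sqrt\alpha$, $z=bx$, and $s=\sigma b^2$, and regard $b$ as a free variable with $N$ and $\sigma$ fixed. In a product frame containing $\partial_x$, the components of $g_{\alpha,s}$ and $Y_{\alpha,s}$ are smooth functions of $(b,z,\tau)$ for $b$ near zero, $\tau\ge0$, and $\tau+z^2>0$. Since $\partial_x=b\partial_z$, the same is true of $\mathcal E=r_\alpha^2\cF(g_{\alpha,s},Y_{\alpha,s})^\vee$.

The components of $\mathcal E$ are invariant under parabolic scaling of $(z,\tau)$, and the arc $\{\tau\ge0,\ \tau+z^2=1\}$ is compact. At $b=0$ we have $\mathcal E=g_N-2\Ric-2\nabla^2f=0$. Hence $\mathcal E=O(b)$ on every $\mathcal Q_{x_0}$, with derivatives. This proves the estimate where $|z|\ge1$, since $\rho$ is bounded below there.

It remains to consider bounded $z$ and $1\le\tau\le C$, where $\rho$ is comparable to $b+|z|$. For each fixed $x$, equations \eqref{eq:flow} and \eqref{eq:first-order} give
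\[
 \mathcal E(b,bx,\tau)=\sigma b^2\delta\,x\tau^{-1/2}\eta+O(b^4).
\]
Thus $\mathcal E-\sigma\delta\,bz\,\tau^{-1/2}\eta$ vanishes to fourth order at $(b,z)=(0,0)$. It is also divisible by $b$, so it is $O(b(b+|z|)^3)$. For the parameters \eqref{eq:square} we have $\delta\le Cb^2$, so the subtracted term obeys the same bound. The derivatives $b\partial_z$, $\partial_\tau$, and $\nabla^{g_N}$ preserve these vanishing properties, which proves the lemma.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
We use a DeTurck gauge. For $(h,c)$ as above, set
\[
 g=g_{\alpha,s}+h,\qquad Y=Y_{\alpha,s}-\beta_{g_{\alpha,s}}(h)+c_3W_3+c_4W_4,
\]
and first solve
\begin{equation}\label{eq:projected}
 \cF(g,Y)=c_1\Gamma_1+c_2\Gamma_2.
\end{equation}
Write the difference of the two sides as
\[
 \cF(g_{\alpha,s},Y_{\alpha,s})+\mathcal Ph-\sum_{j=1}^4c_j\Gamma_j+\mathcal R(h,c),\qquad \mathcal R(0,0)=0.
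\]
On $\mathcal Q_{x_0}$, the rescaled pair $(r_0^{-2}g_{\alpha,s},r_0^2Y_{\alpha,s})$ differs in every $C^l$ norm by $O(\varsigma+\sqrt{\alpha_0})$ from the exact solution
\[
 \bigl(\dd\hat x^2+(1+\hat\tau)g_N,\ (1+\hat\tau)^{-1}\nabla f\bigr).
\]
At this solution the gauged linearization of $\cF$, in orthonormal frames, is $\partial_{\hat\tau}+\partial_{\hat x}^2+(1+\hat\tau)^{-1}\cL_N$. Indeed, the terms containing $\Ric+\nabla Y=\frac12\partial_{\hat\tau}g$ cancel the time derivative of the frame. On the support of $W_j$ at $\tau=1$ we also have $L_{W_j}g_{\alpha,s}=\Gamma_j+O(\alpha_0)$. Using \eqref{eq:local} and $\rho\le1$, we conclude that for small $\|(h,c)\|$,
\[
 \|r^2\DD\mathcal R_{(h,c)}[h',c']\|_0
 \le C\bigl(\varsigma+\sqrt{\alpha_0}+\|(h,c)\|\bigr)\|(h',c')\|.
\]
Fix $\varsigma$ small and then take $\delta_0$ small. Proposition~\ref{prop:linear}, Lemma~\ref{lem:error}, and the contraction principle give a solution of \eqref{eq:projected} with
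\begin{equation}\label{eq:size}
 \|(h,c)\|\le C\sqrt{\alpha_0}.
\end{equation}
The spaces and the linear inverse depend only on $\alpha_0$, so the solution is continuous in $(\alpha,s)$.

We now choose $(\alpha,s)$ so that $c_1=c_2=0$. Work at $\tau=1$ and put $X=\frac y2\partial_y+Y$. Since $\rho^3\le\alpha_0^{3/2}(1+|y|)^3$, estimates \eqref{eq:first-order} and \eqref{eq:size} give
\begin{equation}\label{eq:deviation}
 (g,X)-(\bar g,\bar X)=\xi+O\bigl(\delta^2(1+|y|)^C\bigr),\qquad \xi=\alpha\xi_*+s\xi_1,
\end{equation}
with two derivatives of $g$ and one of $X$. Moreover $g\ge\bar g/2$. Taylor's formula therefore holds on the whole cylinder with a polynomial remainder:
\[
 \cS(g,X)=\DD\cS[g-\bar g,X-\bar X]+\tfrac12\DD^2\cS[\xi,\xi]+O\bigl(\delta^3(1+|y|)^C\bigr).
\]
Pair \eqref{eq:projected} with $v_1$ and $v_2$, and write $\alpha=\alpha_0\hat\alpha$, $s=s_0\hat s$. By \eqref{eq:cokernel} and Theorem~\ref{thm:radial},
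\begin{align*}
 c_1\langle\Gamma_1,v_1\rangle_{\bar\mu}&=2\delta s-4\fc_1\alpha s+O(\delta^3)
 =2\delta s_0\bigl(\hat s(1-\hat\alpha)+O(\delta)\bigr),\\
 c_2\langle\Gamma_2,v_2\rangle_{\bar\mu}&=-64\fc_2\alpha^2-2\fc_1s^2+O(\delta^3)
 =2\fc_1s_0^2\bigl(\hat\alpha^2-\hat s^2+O(\delta)\bigr).
\end{align*}
The map $(\hat s(1-\hat\alpha),\hat\alpha^2-\hat s^2)$ has exactly one zero in the fixed square \eqref{eq:square}, at $(1,1)$, and it is nondegenerate. For small $\delta$, the Brouwer degree gives parameters with $c_1=c_2=0$. Then $\cS(g,X)=0$. The gauged equation is elliptic for small $h$, so the solution is smooth.

The bi-Lipschitz comparison and \eqref{eq:bounds} follow from \eqref{eq:size} and \eqref{eq:deviation}. On the slice $\hat\tau=0$ of each $\mathcal Q_{x_0}$, the metric $r_0^{-2}g$ is $O(\sqrt\delta)$-close in $C^2$ to $\dd\hat x^2+ag_N$ for a constant $a\in[\frac12,2]$. The $\hat x$ component of $r_0^2Y$ is $O(\sqrt\delta)$ there. Since $r_0\ge1$, this proves \eqref{eq:almost}.
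\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a large $k$ and apply Theorem~\ref{thm:gluing} to the sequence $N_i$ of Theorem~\ref{thm:compact}. We obtain solitons $(g_i,X_i)$ on the simply connected manifolds $M_i=\R\times N_i$ of dimension $11(k+1)$. The metrics are complete with uniformly bounded curvature, and $X_i$ is complete because it grows linearly. Naber's theorem provides potentials $f_i$.

If $(M_i,g_i)$ split off a line, the other factor would be compact, because $M_i$ has two ends. The volume growth would then be linear, contrary to the comparison with $\dd y^2+(1+\delta_iy^2)g_{N_i}$. Thus there is no Euclidean factor, and $\lambda_1(M_i)>1/2$ by~\cite{ChengZhou}. Assertions (iii) and (iv) follow from \eqref{eq:almost}, \eqref{eq:bounds}, and (A1).

It remains to bound $\lambda_1$ from above. The field $Z_i=X_i-\nabla f_i$ is Killing, so $\nabla^2(Z_if_i)=L_{Z_i}\nabla^2f_i=0$. As $M_i$ does not split, $Z_if_i$ is constant, and it vanishes at a minimum of $f_i$. Hence $Z_i$ preserves the probability measure $\mu_i$ proportional to $e^{-f_i}\dd V_{g_i}$. The quadratic growth of $f_i$~\cite{CaoZhou} justifies integration by parts, and gives
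\[
 \int(\Delta y-X_iy)\,\dd\mu_i=0,\qquad
 \int y(\Delta y-X_iy)\,\dd\mu_i=-\int|\nabla y|^2\dd\mu_i.
\]
By \eqref{eq:almost}, $\Delta y-X_iy=-y/2+O(\sqrt{\delta_i})$ and $|\nabla y|^2=1+O(\sqrt{\delta_i})$ uniformly on $M_i$. Therefore $\int y\,\dd\mu_i=O(\sqrt{\delta_i})$ and $\int y^2\dd\mu_i=2+O(\sqrt{\delta_i})$. The Rayleigh quotient of $y-\int y\,\dd\mu_i$ gives
\[
 \frac12<\lambda_1(M_i)\le\frac12+C\sqrt{\delta_i}.
\]
This proves the theorem in dimension $11(k+1)$. Taking the product of $M_i$ and $N_i$ with a round shrinking sphere of dimension at least two preserves (i)--(iv), and gives every $n\ge11(k+1)+2$.
\end{proof}

\end{document}
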